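\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\lc{\lesssim}
\def\gc{\gtrsim}
\def\eps{\varepsilon}
\def\loc{{\rm loc}}
\def\inn#1#2{\langle#1,#2\rangle}
\def\fG{\mathfrak G}
\def\fM{\mathfrak M}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cJ{\mathcal J}

\title{Endpoint bounds for maximal averages along curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the maximal operator generated by the dilates of a nondegenerate curve in $\R^d$ is of restricted weak type $(d,d)$ for every $d\ge3$. Thus the Besicovitch set obstruction which rules out the endpoint estimate for circles is confined to the plane. We determine all Lorentz space bounds at the critical exponent, for both the global and the local operator, and prove $L^p\to L^q$ bounds on the critical line of the Knapp example. An appendix treats curves of finite type.
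\end{abstract}

\maketitle

\section{Introduction}

For a smooth curve $\gamma:[0,1]\to\R^d$ define
$$Af(x,t)=\int_0^1f(x+t\gamma(s))\,ds$$
and
$$Mf(x)=\sup_{t>0}|Af(x,t)|,\qquad M_\loc f(x)=\sup_{1\le t\le2}|Af(x,t)|.$$
We assume that $\gamma$ is \emph{nondegenerate}: the matrix $G_s$ with columns $\gamma'(s),\dots,\gamma^{(d)}(s)$ is invertible for every $s$. In three dimensions these averages are basic examples of Fourier integral operators with folding canonical relations. Bennett and Seeger \cite[Appendix I]{BS} used this structure to obtain Lorentz space bounds for a single average at the critical exponents. Our subject is the critical exponent for the maximal operators, in all dimensions.

The operator $M$ is bounded on $L^p$ precisely when $p>d$. For $d=2$ this is Bourgain's theorem \cite{Bo2}. For $d=3$ it was proved by Ko, Lee and Oh \cite{KLO1} and by Beltran, Guo, Hickman and Seeger \cite{BGHS}, after Pramanik and Seeger \cite{PS} had treated large $p$. The case $d=4$ is due to Gan, Maldague and Oh \cite{GMO}. Following partial results in \cite{KLO2}, \cite{GMO}, \cite{OW}, the remaining dimensions were recently settled by Gan, Oh and Shin \cite{GOS}.

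These results leave the exponent $p=d$ undecided, and related problems point in both directions. The spherical maximal operator in three or more dimensions is of restricted weak type at its critical exponent \cite{Bo1}. For circles the corresponding statement is false, because of Besicovitch sets \cite{STW}. The same sets force a logarithmic loss in the critical restricted weak type bound for the extension operator on large spheres \cite{BS}. For curves we obtain a complete answer.

\begin{theorem}\label{main}
Let $d\ge3$ and $0<r_1,r_2\le\infty$.

(i) $M$ maps $L^{d,r_1}(\R^d)$ to $L^{d,r_2}(\R^d)$ if and only if $r_1\le1$ and $r_2=\infty$.

(ii) $M_\loc$ maps $L^{d,r_1}(\R^d)$ to $L^{d,r_2}(\R^d)$ if and only if $r_1\le1$ and $r_2\ge d$.
\end{theorem}

As far as we know the positive statements are new even for the helix. There is also an off-diagonal endpoint theorem. Let $\mathcal T$ be the closed triangle with vertices
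$$P_0=(0,0),\qquad P_1=\Big(\frac1d,\frac1d\Big),\qquad P_2=\Big(\frac2{3d-1},\frac{2(d-1)}{d(3d-1)}\Big).$$

\begin{theorem}\label{offdiag}
Let $d\ge3$. Then $M_\loc:L^p\to L^q$ is bounded if $(1/p,1/q)$ lies on the open segment $(P_1,P_2)$. It is unbounded if $(1/p,1/q)\notin\mathcal T$.
\end{theorem}

Interpolation with $L^\infty$ gives the interior of $\mathcal T$, which for $d=3$ is a theorem of Beltran, Duncan and Hickman \cite{BDH}. For circles see Schlag \cite{Sc} and Lee \cite{L}. Our argument does not reach the edge $(P_0,P_2]$, and we leave that case open.

Both theorems come from an estimate for level sets. Put $D=d(d+1)/2$. Let $\fM$ be the class of Borel measures $m$ on $\R^d\times[1,2]$ with $m(B)\le r^d$ for every ball $B$ of radius $r$, and let
$$f^*(x)=\sup_{r\ge1}r^{-d}\int_{|v|\le r}|f(x+v)|\,dv.$$

\begin{theorem}\label{level}
Let $d\ge3$, $0\le\theta<1/(d-1)$ and $q=d+\theta D$. There are $c_0>0$ and $c\ge0$, with $c>0$ if $\theta=0$, such that, with $\Psi(r)=\min\{r,1/r\}^c$,
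\begin{equation}\label{levelest}
m\big\{(x,t):Af(x,t)>\alpha,\ f^*(x)\le c_0\alpha^2\big\}\lc\alpha^{-q}\|f\|_1^\theta\int\Psi(\alpha^d|\xi|)|\widehat f(\xi)|^2d\xi
\end{equation}
for all $m\in\fM$, $0<\alpha\le1$, and $f\in C_c^\infty$ with $0\le f\le1$.\footnote{Constants implied by $\lc$, $\gc$, $\approx$ may depend on $d$, the curve and the exponents. They never depend on functions, measures, levels or scales.}
\end{theorem}

Thus for $\theta=0$ the level $\alpha$ essentially involves only the frequencies $|\xi|\approx\alpha^{-d}$. Summation over dilations then yields the bound for $M$, and summation over levels yields the bound for $M_\loc$.

The main point of the proof is that two \emph{separated} arcs obey a better estimate than the whole curve, with an exponent strictly below the critical one (Proposition \ref{twoarcs}). This gain absorbs all the losses incurred by decoupling, and the return to the linear operator costs nothing.

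Several ingredients have a history. Bilinear estimates were used for endpoint maximal bounds in \cite{L}. Decompositions according to the sizes of $\inn\xi{\gamma^{(j)}(s)}$ occur in \cite{BGHS}, \cite{KLO2}, \cite{GMO}, and the rescaling of fractal measures in \cite{KLO1}. Proposition \ref{weighted} is a form of refined decoupling, see \cite{GIOW} and \cite{CLPY}; its proof approximates cones by cylinders as in \cite{PS}. We apply it to positive functions in the manner of the high-low method, \emph{cf.} \cite{GGW}. The theorem of \cite{GOS} is not used, and follows from Theorem \ref{main} by interpolation, but we claim no novelty for arguments which lead only to the range $p>d$.

\medskip

{\it Structure of the paper.} In \S\ref{prep} we normalize the curve and record two geometric lemmata. The necessary conditions are proved in \S\ref{lower}. In \S\ref{basic} we decompose the operator and state the two main propositions, from which the theorems are deduced in \S\ref{sum}. The propositions are proved in \S\ref{prooftwo} and \S\ref{proofweighted}. The appendix, \S\ref{app}, deals with curves of finite type.

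\section{Preparation of the curve}\label{prep}

Let $\gamma_\circ(s)=(s,s^2/2!,\dots,s^d/d!)$, and let $\fG$ be the class of curves with $\|\gamma-\gamma_\circ\|_{C^{d+1}[0,1]}\le\eps_0$, where $\eps_0=\eps_0(d)$ is small. For a nondegenerate curve $\gamma$ and $I=[s_0,s_0+u]$ put
\begin{gather*}
T_I=G_{s_0}\,{\rm diag}(u,\dots,u^d),\qquad \gamma_I(s)=T_I^{-1}\big(\gamma(s_0+us)-\gamma(s_0)\big),\\
S_I(x,t)=\big(T_I^{-1}(x+t\gamma(s_0)),t\big).
\end{gather*}
By Taylor's formula $\gamma_I\in\fG$ if $u\le u_0(\gamma)$. Moreover $|\det T_I|\approx u^D$ and $u^d|\xi|\lc|T_I^t\xi|\lc u|\xi|$. The preimage under $S_I$ of a ball of radius $r$ is an ellipsoid of volume $\approx u^Dr^{d+1}$ whose axes are $\gc u^dr$. Covering it by balls of radius $u^dr$ we find
\begin{equation}\label{push}
m\in\fM\quad\implies\quad C^{-1}u^{d-D}(S_I)_*m\in\fM.
\end{equation}

If $m\in\fM$, then the convolution of $m$ with $R^{d+1}(1+R|z|)^{-d-2}$ is $O(R)$. In particular
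\begin{equation}\label{trace}
\int|F|^2dm\lc R\|F\|_{L^2(\R^{d+1})}^2\quad\text{if $\widehat F$ is supported in }\{|\zeta|\le R\}.
\end{equation}

We write $y_j(s)=y_j(s,\xi)=\inn\xi{\gamma^{(j)}(s)}$ and $y=(y_1,\dots,y_d)=G_s^t\xi$, so that $|y|\approx|\xi|$.

\begin{lemma}\label{zeros}
For each $\xi\ne0$ there is a set $Z\subset[0,1]$ of $O(1)$ points, including $0$ and $1$, with the following properties.

(i) On each component of $[0,1]\setminus Z$ there is $n\le d$ such that $|y_n|\approx|\xi|$ and $y_1,\dots,y_n$ have no zeros.

(ii) With $\ell(s)={\rm dist}(s,Z)$ we have $|y_j(s)|\lc\ell(s)^{1-j}|y_1(s)|$ for $1\le j\le d$.

The constants are uniform for $\gamma\in\fG$.
\end{lemma}

\begin{proof}
Since $|y'|\lc|\xi|$ we can divide $[0,1]$ into $O(1)$ intervals on each of which some $|y_n|\approx|\xi|$. By Rolle's theorem $y_1,\dots,y_{n-1}$ have $O(1)$ zeros there. Let $Z$ consist of these zeros and the endpoints.

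We show $|y_{j+1}|\lc|y_j|/\ell$ for $j=n,n-1,\dots,1$. The case $j=n$ is clear. If the bound holds for $j+1$, then $|y_{j+1}|\approx|y_{j+1}(s)|$ within distance $\ell(s)/2$ of $s$. As $y_j$ does not vanish there, $|y_j(s)|\gc\ell(s)|y_{j+1}(s)|$. This proves (ii) for $j\le n$. For $j>n$ use $|y_j|\lc|y_n|$.
\end{proof}

For $\zeta=(\xi,\xi_0)\in\R^{d+1}$ let $\Phi_\zeta(s)=\inn\xi{\gamma(s)}-\xi_0$. For each $s$ the numbers $\Phi_\zeta^{(j)}(s)$, $0\le j\le d$, are linear coordinates for $\zeta$. Let $\mathbf n(s)$ be the vector whose coordinates are $(0,\dots,0,1)$.

\begin{lemma}\label{bilinear}
Let $d\ge3$ and $\gamma\in\fG$, and let $J_1,J_2\subset[0,1]$ be intervals at distance at least $1/4$. Let $0<w\le R$, and suppose that $\widehat{F_i}$ is supported in $\{|\zeta|\le R\}$ and in the $w$-neighborhood of the cone $\bigcup_{s\in J_i}\R\mathbf n(s)$. Then for $m\in\fM$
$$\int|F_1F_2|\,dm\lc(Rw)^{1/2}\|F_1\|_2\|F_2\|_2.$$
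\end{lemma}

\begin{proof}
Let $\Pi(s,s')$ be the plane spanned by $\mathbf n(s)$ and $\frac{\mathbf n(s')-\mathbf n(s)}{s'-s}$, where the quotient means $\mathbf n'(s)$ if $s=s'$. For $\gamma_\circ$ the vector $\mathbf n(s)$ is the image of $(1,s,\dots,s^d)$ under a fixed invertible matrix. Since $d\ge3$, cubic Hermite interpolation shows that the four vectors spanning $\Pi(s_1,s_1')$ and $\Pi(s_2,s_2')$ are independent for $s_i,s_i'\in J_i$. By compactness these planes are uniformly transversal, and this persists for $\gamma\in\fG$ if $\eps_0$ is small.

Let $\Omega_i$ be the $2w$-neighborhood of the $i$th cone. The difference of two points of $\Omega_1\cap(\zeta-\Omega_2)$ is within $O(w)$ of a plane of each kind, and is therefore $O(w)$. Hence $|\Omega_1\cap(\zeta-\Omega_2)|\lc w^{d+1}$.

Tile $\R^{d+1}$ by cubes $B$ of side $1/w$. Let $\eta_B$ be translates of an adapted Schwartz function, with $|\eta_B|\ge1$ on $B$ and Fourier support in $\{|\zeta|\le w\}$. By \eqref{trace}, Plancherel's theorem and the Cauchy--Schwarz inequality,
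\begin{align*}
\int_B|F_1F_2|\,dm&\lc m(B)^{1/2}R^{1/2}\|\eta_B^2F_1F_2\|_2\\
&\lc w^{-d/2}R^{1/2}w^{(d+1)/2}\|\eta_BF_1\|_2\|\eta_BF_2\|_2.
\end{align*}
Now sum over $B$.
\end{proof}

\section{Lower bounds}\label{lower}

The Wronskian $\det(\gamma,\gamma',\dots,\gamma^{(d-1)})$ is nonzero at some $s_0\in(0,1)$, since otherwise a subarc would lie in a hyperplane. Choose $e$ with $\inn e{\gamma(s_0)}=-1$ and $\inn e{\gamma^{(j)}(s_0)}=0$ for $1\le j<d$. If $t=\inn ex>0$, then $|\inn e{x+t\gamma(s)}|\lc t|s-s_0|^d$. For large constants $C\ll C'$ let
$$E_u=\{v:|v|\le C',\ |\inn ev|\le u^d\}.$$
Then $|E_u|\approx u^d$ and
\begin{equation}\label{knapp}
A1_{E_u}(x,\inn ex)\gc u\inn ex^{-1/d}\quad\text{if }|x|\le C,\ u^d\le\inn ex\le2.
\end{equation}

The function $f=\sum_{j=1}^n2^j1_{E_{2^{-j}}}$ has $L^{d,r_1}$ norm $\approx n^{1/r_1}$, while $M_\loc f\gc n$ on a fixed set of positive measure. So $r_1\le1$ is necessary in both parts of Theorem \ref{main}. Next, \eqref{knapp} gives $\|M1_{E_u}\|_{d,r_2}\gc u(\log1/u)^{1/r_2}$, which forces $r_2=\infty$ in (i). Finally let $E$ be the union, over $1\le j\le n$, of $2^{jd}$ widely separated translates of $E_{2^{-j}}$. Then $|E|\approx n$ and $\|M_\loc1_E\|_{d,r_2}\gc n^{1/r_2}$, so $r_2\ge d$ is necessary in (ii).

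Suppose now that $M_\loc$ maps $L^p$ to $L^q$. Translation invariance gives $p\le q$. Testing on the $u$-neighborhood of $\gamma$, for $|x|\le u$, gives $d/q\ge(d-1)/p$. If $E=T_I([-C,C]^d)$ with $I=[s_0,s_0+u]$, then $M_\loc1_E\ge u$ on $T_I([-1,1]^d)-[1,2]\gamma(s_0)$, a set of measure $\gc u^{D-d}$. Hence
\begin{equation}\label{line}
1+(D-d)/q\ge D/p.
\end{equation}
These three conditions define $\mathcal T$. The segment $[P_1,P_2)$, on which \eqref{line} is an equality, is parametrized by
\begin{equation}\label{param}
q=d+\theta D,\qquad p=q/(1+\theta),\qquad 0\le\theta<1/(d-1).
\end{equation}

\section{Basic decompositions}\label{basic}

In this section $\gamma\in\fG$, and all constants are uniform in $\gamma$. Products and quotients of vectors are taken coordinatewise.

\subsection{Types}
A \emph{type} is a vector $\mu\in\{1,2,4,\dots\}^d$ with $\mu_i\le2\mu_j$ for $i<j$. Observe that $\sum_\mu\mu_d^{-\eps}<\infty$ for every $\eps>0$. Let $\chi_1\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, let $\chi_l(r)=\chi_1(r/l)-\chi_1(2r/l)$ for $l=2,4,\dots$, and define
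$$b_\mu(y)=\prod_{j=1}^d\chi_{\mu_j}\big(|(y_1,\dots,y_j)|\big).$$
The sum of $b_\mu$ over all types is $1$, and the functions $b_\mu(\mu\,\cdot)$ form a bounded subset of $C_c^\infty$. On the support of $b_\mu$,
\begin{equation}\label{supp}
|(y_1,\dots,y_j)|\le2\mu_j,\qquad\text{and}\quad|(y_1,\dots,y_j)|\ge\mu_j/2\ \text{ if }\mu_j>1.
\end{equation}
Let $\Xi_\mu$ be the set of $\xi$ such that $y(s,\xi)\in{\rm supp}\,b_\mu$ for some $s$.

Put $L(r)=\max_{1\le j\le d}\mu_jr^j$ and define $\rho\in(0,1]$ by $L(\rho)=1$. The maximizing index is nondecreasing in $r$. So there are numbers
$$\rho=\rho_0\le\rho_1\le\dots\le\rho_d=1$$
with $L(r)=\mu_kr^k$ for $\rho_{k-1}<r<\rho_k$. Set $K_k=\rho_k/\rho_{k-1}$. Then $L(\rho_j)=\prod_{k\le j}K_k^k$, and $\mu_j\rho_j^j\le L(\rho_j)$ gives
\begin{equation}\label{muK}
\mu_j\le\prod_{k=1}^dK_k^{\min\{j,k\}}\le\rho^{-j}.
\end{equation}

\subsection{The operators}
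Fix an even function $\omega_0\approx(1+|\cdot|)^{-d-2}$ on $\R$, of integral $1$, with Fourier support in $[-1,1]$. It may be obtained by convolving $(1+|\cdot|)^{-d-2}$ with a nonnegative band-limited Schwartz function. Let $\omega(x)=\prod_j\omega_0(x_j)$. For $\nu\in(0,\infty)^d$ let $\omega_{s,\nu}(x)$ be the multiple of $\omega(\nu\,G_s^{-1}x)$ which has integral $1$; its Fourier transform is $\widehat\omega(y(s,\xi)/\nu)$. We shall use the positive operators
$$W_{\nu,J}f(x,t)=\int_Jf*\omega_{s,\nu}(x+t\gamma(s))\,ds,\qquad W_\nu=W_{\nu,[0,1]}.$$

We call $a$ a \emph{symbol of type $\mu$} if it is supported in ${\rm supp}\,b_\mu$ and the inverse Fourier transform of $a(\mu\,\cdot)$ is $O(\omega)$. This implies that $a(\mu\,\cdot)$ is bounded in $C^1$. An \emph{operator of type $\mu$} is one of the form
$$H_Jh(x,t)=(2\pi)^{-d}\int_J\int e^{i\inn\xi{x+t\gamma(s)}}a(y(s,\xi))\widehat h(\xi)\,d\xi\,ds,$$
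with such a symbol and an interval $J\subset[0,1]$. Clearly
\begin{equation}\label{dom}
|H_Jh|\lc W_{\mu,J}|h|.
\end{equation}

Fix a Schwartz function $\psi(t)$ with $\psi(0)=0$, $|\psi|\ge1$ on $[1,2]$ and ${\rm supp}\,\widehat\psi\subset[-1,1]$. If $\zeta$ lies in the space-time Fourier support of $\psi H_Jh$, then
\begin{equation}\label{spec}
|\Phi_\zeta(s)|\le1\quad\text{and}\quad y(s,\xi)\in{\rm supp}\,a\qquad\text{for some }s\in\overline J.
\end{equation}

\begin{lemma}\label{elem}
Let $H=H_{J_0}$ be of type $\mu$.

(i) For $1\le t\le2$ we have $|Hh(x,t)|\lc\mu_2\cdots\mu_d\|h\|_1$.

(ii) If $J$ runs through a partition of $[0,1]$ into intervals of equal length $r\ge\rho_1$, then
$$\sum_J\|\psi H_{J\cap J_0}h\|_{L^2(\R^{d+1})}^2\lc\rho^2\int_{\Xi_\mu}|\widehat h|^2.$$
\end{lemma}

\begin{proof}
We have $\omega_{s,\mu}(v)\lc\mu_1\cdots\mu_d(1+\mu_1|v|)^{-2}$. Put $v=x-x'+t\gamma(s)$ and integrate in $s$; with \eqref{dom} this gives (i).

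For (ii) fix $\xi\neq0$. We claim that $\ell(s)\lc\rho_1$ if $y(s)\in{\rm supp}\,b_\mu$. We may assume $\rho_1<1$. Then $\mu_k\rho_1^k=L(\rho_1)\ge\max\{1,\mu_1\rho_1\}$ for some $k\ge2$. By \eqref{supp} and Lemma \ref{zeros}(ii), $\mu_k\lc\ell(s)^{1-k}\mu_1$, and the claim follows. Thus only $O(1)$ intervals $J$ contribute at $\xi$. Since $\psi(0)=0$, it remains by Plancherel's theorem to show that for every interval $J'$
$$\Big|\int_{J'}e^{it\inn\xi{\gamma(s)}}a(y(s))\,ds\Big|\lc\rho(1+|t|^{-1}).$$
If $\rho_1=\rho$ this follows from the claim. Otherwise $\mu_1=1/\rho>1$ and $|y_1|\approx\mu_1$ on the support. After one integration by parts it suffices to see that $a(y(s))\mu_1/y_1(s)$ has variation $O(1)$. This is a Lipschitz function of $y/\mu$, so we need $\int|y_j'|/\mu_j\,ds\lc1$, the integral being taken over the support. Consider a component as in Lemma \ref{zeros}(i). If $j<n$, then $y_j$ is monotone, and $|y_j|\le2\mu_j$ on the support. If $j\ge n$, then $|y_j'|\lc|\xi|\approx|y_n|\lc\mu_j$ on the support. In both cases the bound follows.
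\end{proof}

Our first main estimate measures an oscillatory piece against its positive majorant.

\begin{proposition}\label{weighted}
Let $P\ge2$ and $\eps>0$. Let $H$ be of type $\mu$, $m\in\fM$, and $|h|\le f\le1$, where $0\ne f\in L^1$. Then
$$\int\frac{|Hh|^{2P-2}}{(W_\mu f)^{P-2}}\,dm\lc\mu_d^\eps\prod_{k=1}^dK_k^{k-\min\{P,\,1+k(k+1)/2\}}\int_{\Xi_\mu}|\widehat h|^2.$$
\end{proposition}

\subsection{Two separated arcs}
Let $J_1,J_2\subset[0,1]$ be intervals at distance at least $1/4$, and let $A_if(x,t)=\int_{J_i}f(x+t\gamma(s))ds$. We decompose both these operators and the majorants $W_\nu$, where $\nu$ is a type:
$$A_i=\sum_\mu H_{i,\mu},\qquad W_\nu=\sum_\mu H_{\nu,\mu}.$$
Here $H_{i,\mu}$ has symbol $b_\mu$ and $H_{\nu,\mu}$ has symbol $b_\mu(y)\widehat\omega(y/\nu)$. By \eqref{supp} the latter vanishes unless $\mu_j\lc\nu_j$ for all $j$. Since
\begin{equation}\label{conv}
\omega_0*\big(r^{-1}\omega_0(\cdot/r)\big)\lc\omega_0\qquad\text{for }0<r\lc1,
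\end{equation}
all these operators are of type $\mu$, uniformly in $\nu$.

Call $\mu$ \emph{curved} if $\mu_d\ge16\mu_1$, and \emph{flat} otherwise. Let $\cC$ be the union of the sets $\Xi_\mu$ over curved $\mu$. Given $\eps>0$ put
$$V^\flat f=\sum_{\mu\text{ flat}}\Big(|H_{1,\mu}f|+|H_{2,\mu}f|+\sum_\nu\nu_d^{-\eps}|H_{\nu,\mu}f|\Big),$$
and define $V^\sharp$ in the same way with curved $\mu$.

\begin{proposition}\label{twoarcs}
Let $d,\theta,q$ be as in Theorem \ref{level}, and let $\eps>0$ be sufficiently small. Suppose that $0\le f\le1$, $f\in L^1$ and $f=g+h$, where $\widehat g,\widehat h\in L^1$ and $|h|\lc f$. Then for $m\in\fM$ and $0<\beta\le1/2$
\begin{multline*}
m\big\{A_1f>\beta,\ A_2f>\beta,\ V^\flat f+V^\sharp g\le\beta/2\big\}\\
\lc\beta^{-q+\eps}\|f\|_1^\theta\int_\cC(1+|\xi|)^{-\eps}|\widehat h(\xi)|^2d\xi.
\end{multline*}
\end{proposition}

\section{Estimation of the level sets}\label{sum}

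We now deduce the theorems from Proposition \ref{twoarcs}. From here on
$$\delta=\tfrac12\big(1-(d-1)\theta\big)\in(0,\tfrac12].$$
Fix $\eps\le\delta$ as in the proposition. Let $c=\eps/(4d)$ if $\theta=0$, and $c=0$ otherwise.

\subsection{Proof of Theorem \ref{level}}
By subdividing the curve we may replace $[0,1]$ by an interval $I_0$ of small length $u_0$.

Up to a null set, $I_0\times I_0$ is the disjoint union of the squares $J\times J'$, where $J,J'$ are nonadjacent dyadic subintervals of equal length with adjacent parents. Call these Whitney pairs. Fix $(x,t)$ and write $a_J=\int_Jf(x+t\gamma(s))ds$. Let $B_u$ be the maximum of $\min\{a_J,a_{J'}\}$ over Whitney pairs of length $u/4$, where $u=2^{-j}u_0$. Each $J$ has at most three partners, so
$$(Af)^2=\sum a_Ja_{J'}\le6Af\sum_uB_u.$$
Since $B_u\le u/4$, the terms with $u<\alpha/6$ contribute at most $\alpha/2$ to $6\sum B_u$. Put
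$$\beta_u=c_1(\alpha/u)^{1+\eps/(2q)},\qquad\alpha/6\le u\le u_0.$$
If $c_1$ is small, then $c_1\alpha^2\le\beta_u\le1/2$, and $Af>\alpha$ implies $B_u>2u\beta_u$ for some $u\ge\alpha/6$. We shall prove
\begin{equation}\label{scaleu}
m\{B_u>2u\beta_u,\ f^*\le c_0\alpha^2\}\lc u^{-q}\beta_u^{-q+\eps}\|f\|_1^\theta\cJ_u,
\end{equation}
where $\cJ_u=\int\Psi(u^d|\xi|)|\widehat f|^2d\xi$. This can be summed over $u$ to give \eqref{levelest}, because
$$u^{-q}\beta_u^{-q+\eps}\lc\alpha^{-q}(\alpha/u)^{\eps/2}\quad\text{and}\quad\cJ_u\lc(u/\alpha)^{\eps/4}\cJ_\alpha.$$

Fix $u$ and write $\beta=\beta_u$. The parents of a Whitney pair form an interval $I$ of length $u$, and these intervals have bounded overlap. There are three possible positions of the pair in $I$; we fix one, and let $J_1,J_2$ be the corresponding quarters of $[0,1]$. For an operator $H$ associated with $\gamma_I$ write
$$H^If=[H(f\circ T_I)]\circ S_I,$$
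and use the same notation for $A_i$, $V^\flat$, $V^\sharp$. We must estimate the set where $A_1^If>2\beta$ and $A_2^If>2\beta$ for some $I$.

\medskip

{\it Counting intervals.} The vector $y$ formed from $\gamma_I$ and $T_I^t\xi$ has components $u^jy_j(s,\xi)$, $s\in I$, where $y_j$ refers to $\gamma$. Lemma \ref{zeros}(ii) gives
$$u^j|y_j|\lc(u/\ell)^{j-1}u|y_1|,\qquad u|y_1|\gc(\ell/u)^{d-1}u^d|\xi|.$$
For curved types \eqref{supp} requires the first component to be at most a quarter of the length of the vector. This forces $\ell\lc u$, and hence
\begin{equation}\label{count1}
\#\{I:T_I^t\xi\in\cC\}\lc1.
\end{equation}
For any type, $T_I^t\xi\in\Xi_\mu$ implies $u^d|\xi|\lc\mu_d$, and in that case
\begin{equation}\label{count2}
\#\{I:T_I^t\xi\in\Xi_\mu\}\lc\Big(\frac{\mu_d}{u^d|\xi|}\Big)^{1/(d-1)}\lc\Big(\frac{\mu_d}{u^d|\xi|}\Big)^{1/2}.
\end{equation}
The last step uses $d\ge3$.

\medskip

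{\it The main term.} Let $\widehat\phi\in C_c^\infty(\{|\xi|<2\})$ equal $1$ on the unit ball. Let $\phi^u$ and $\omega^u$ be the $L^1$-normalized dilates of $\phi$ and $\omega$ to the spatial scale $u^d$. Put $F=(f+f*\omega^u)/2$, so that $f/2\le F\le1$, $\|F\|_1=\|f\|_1$ and $|\widehat F|\le|\widehat f|$. Write $F=g+h$, with $g=F*\phi^u$ if $\theta=0$ and $g=0$ if $\theta>0$. By \eqref{conv} we have $|g|\lc f*\omega^u$, and so $|h|\lc F$.

Apply Proposition \ref{twoarcs} to $\gamma_I$, $F\circ T_I$ and the measure in \eqref{push}. Changing variables, we obtain
\begin{multline*}
m\big\{A_1^IF>\beta,\ A_2^IF>\beta,\ V^{\flat,I}F+V^{\sharp,I}g\le\beta/2\big\}\\
\lc u^{D-d}\beta^{-q+\eps}\big(u^{-D}\|f\|_1\big)^\theta u^{-D}\int_{T_I^t\xi\in\cC}(1+u^d|\xi|)^{-\eps}|\widehat h|^2d\xi.
\end{multline*}
If $\theta=0$ then $\widehat h$ vanishes for $u^d|\xi|\le1$. So by \eqref{count1} the sum over $I$ is bounded by the right side of \eqref{scaleu}.

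\medskip

{\it The remaining terms.} Let $F'=F*\phi$ and $F''=F-F'$. We still have to consider the sets where one of $V^{\flat,I}F'$, $V^{\flat,I}F''$, $V^{\sharp,I}g$ exceeds $\beta/6$.

We have $f^*(x+v)\le(1+|v|)^df^*(x)$ and $\int(1+|v|)^d\omega(v)dv<\infty$. Consequently $|F'(x+v)|\lc(1+|v|)^df^*(x)$. Only $O(1)$ types $\mu$ contribute to $V^{\flat,I}F'$, so \eqref{dom} gives $V^{\flat,I}F'(x,t)\lc f^*(x)$ for $1\le t\le2$. This is less than $\beta/6$ where $f^*\le c_0\alpha^2$, provided $c_0$ is small.

Let $H$ be of type $\mu$, and let $\widehat{G_R}$ be supported where $|\xi|\approx R\ge1$. Then $\psi H^IG_R$ has Fourier support in a ball of radius $O(R)$. By \eqref{trace} and Lemma \ref{elem}(ii),
\begin{equation}\label{L2I}
\int|H^IG_R|^2dm\lc R\rho^2\int_{T_I^t\xi\in\Xi_\mu}|\widehat{G_R}|^2.
\end{equation}

Suppose $\mu$ is flat. Then all $\mu_j$ are comparable and $\rho\lc1/\mu_d$. If $G_R$ are the Littlewood--Paley pieces of $F''$, then \eqref{count2} and \eqref{L2I} give
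$$\sum_I\int|H^IG_R|^2dm\lc u^{-d}\mu_d^{-1}(u^dR/\mu_d)^{1/2}\|G_R\|_2^2.$$
Only $u^dR\lc\mu_d$ occurs, and for such $R$ we have $(u^dR/\mu_d)^{1/4}\lc\mu_d^c\Psi(u^dR)$. The Cauchy--Schwarz inequality in $R$ therefore yields
$$\sum_I\int|H^IF''|^2dm\lc u^{-d}\mu_d^{c-1}\cJ_u.$$
Also $|H^IF''|\lc\mu_d^{d-1}u^{-D}\|f\|_1$ by Lemma \ref{elem}(i). Hence
$$\sum_I\int|H^IF''|^{2+\theta}dm\lc\mu_d^{-\delta}u^{-q}\|f\|_1^\theta\cJ_u.$$
We sum over $\mu$ and $\nu$ by Minkowski's inequality and conclude that
$$\sum_Im\{V^{\flat,I}F''>\beta/6\}\lc\beta^{-2-\theta}u^{-q}\|f\|_1^\theta\cJ_u.$$
This suffices, as $2+\theta\le q-1$.

Finally let $\theta=0$ and let $\mu$ be curved. As $u_0$ is small, only frequencies $1\le R\lc u^{-d}$ contribute to $H^Ig$. Since $\rho\le\mu_d^{-1/d}$, we get from \eqref{count1} and \eqref{L2I} in the same way
$$\sum_I\int|H^Ig|^2dm\lc\mu_d^{-2/d}u^{-d}\cJ_u.$$
Thus $\sum_Im\{V^{\sharp,I}g>\beta/6\}\lc\beta^{-2}u^{-d}\cJ_u$, and \eqref{scaleu} is proved. \qed

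\subsection{Proof of Theorems \ref{main} and \ref{offdiag}}
Let $f\in C_c^\infty$, $0\le f\le1$. For any measurable $t:\R^d\to[1,2]$, the image of Lebesgue measure under $x\mapsto(x,t(x))$ is a fixed multiple of a measure in $\fM$. So \eqref{levelest} bounds the Lebesgue measure of $\{M_\loc f>\alpha,\ f^*\le c_0\alpha^2\}$.

Let $\theta=0$, and let $f^{**}$ be defined like $f^*$ with the supremum over all $r>0$. We rescale to $2^k\le t\le2^{k+1}$ and use the Hardy--Littlewood theorem to get, for $0<\alpha\le1$,
\begin{align*}
|\{Mf>\alpha\}|&\lc|\{f^{**}>c_0\alpha^2\}|+\alpha^{-d}\sum_{k\in\mathbb Z}\int\Psi(2^k\alpha^d|\xi|)|\widehat f|^2d\xi\\
&\lc\alpha^{-d}\|f\|_1.
\end{align*}
Summing over dyadic $\alpha\le1$ instead gives
$$\|M_\loc f\|_d^d\lc\sum_\alpha\Big(\alpha^{d-2}\|f\|_1+\int\Psi(\alpha^d|\xi|)|\widehat f|^2d\xi\Big)\lc\|f\|_1.$$

For $\theta>0$ note that $f^*\le\|f\|_1$, whence $|\{f^*>c_0\alpha^2\}|\lc(\alpha^{-2}\|f\|_1)^{1+\theta}$. Since $2+2\theta\le q$ we obtain
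$$|\{M_\loc f>\alpha\}|\lc\alpha^{-q}\|f\|_1^{1+\theta}.$$

These three inequalities extend to characteristic functions of open sets by monotone convergence, and then to those of Borel sets by outer regularity. As $L^{d,\infty}$ is normable, the first two give $M:L^{d,1}\to L^{d,\infty}$ and $M_\loc:L^{d,1}\to L^d$. The third is a restricted weak type bound at every point \eqref{param}. Both $p$ and $q$ vary along this segment and $p\le q$, so real interpolation gives the strong type bounds in its interior. Together with \S\ref{lower} this proves both theorems. \qed

\section{Proof of Proposition \ref{twoarcs}}\label{prooftwo}

Let $X$ be the set to be estimated, and put
$$\cE=\|f\|_1^\theta\int_\cC(1+|\xi|)^{-\eps}|\widehat h|^2d\xi,\qquad K_*=K_1\cdots K_{d-1}.$$
We first claim that if $H$ is of curved type $\mu$, then for $\tau>0$, $\kappa\ge1$ and fixed $|\sigma|\le\delta$,
\begin{equation}\label{key}
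m\{|Hh|\ge\tau,\ W_\mu f\le\kappa\tau\}\lc\kappa^q\mu_d^{2\eps}\,\tau^{-q}(\tau K_d)^{-\sigma}K_*^{-\delta}\,\cE.
\end{equation}
Let $e_k=\sum_{j=2}^d\min\{j,k\}$, so that $e_k\le k(d-1)$ and $e_d=D-1$. If the set in \eqref{key} has positive measure, then Lemma \ref{elem}(i) and \eqref{muK} give
$$1\lc\Big(\tau^{-1}\|f\|_1\prod_kK_k^{e_k}\Big)^\theta.$$
Combine this with Proposition \ref{weighted} for $P=d+\theta e_d+\sigma=q-\theta+\sigma$; note that $P>2$. The measure is then
$$\lc\kappa^{P-2}\mu_d^{2\eps}\tau^{-q-\sigma}\prod_kK_k^{k+\theta e_k-\min\{P,\,1+k(k+1)/2\}}\,\cE.$$
For all $k$ we have $k+\theta e_k\le2k-2\delta\le1+k(k+1)/2-2\delta$. For $k<d$ we also have $k+\theta e_k\le P-\sigma-1\le P-\delta$. So the exponent of $K_d$ is $-\sigma$ and the other exponents are at most $-\delta$. This proves \eqref{key}.

We use \eqref{key} to control the majorants and to discard all types except those resembling the Knapp example. The latter are handled by Lemma \ref{bilinear}.

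\subsection{The majorants}
Let $U=\sup_\nu\nu_d^{-\eps}W_\nu f\le1$, the supremum being over all types. Let $\tau\ge\beta$, and consider a point of $X$ where $\tau<U\le2\tau$. For some $\nu$ we have $\nu_d^{-\eps}W_\nu f>\tau$. Since $V^\flat f+V^\sharp g\le\tau/2$ it follows that
$$\sum_{\mu\text{ curved}}|H_{\nu,\mu}h|>\tfrac12\tau\nu_d^\eps.$$
So for some curved $\mu$
$$|H_{\nu,\mu}h|\gc\tau\nu_d^\eps\mu_d^{-\eps},\qquad\text{while}\qquad W_\mu f\le2\tau\mu_d^\eps.$$
We apply \eqref{key} with $\kappa\approx\mu_d^{2\eps}$ and $\sigma=\sigma_0:=(3q+4)d\eps$, which is at most $\delta$ for small $\eps$. By \eqref{muK}, $K_d^{-\sigma_0}K_*^{-\delta}\le\mu_d^{-\sigma_0/d}$. Therefore
$$m(X\cap\{\tau<U\le2\tau\})\lc\sum_{\nu,\mu}\nu_d^{-\eps}\mu_d^{-\eps}\tau^{-q-\sigma_0}\cE\lc\tau^{-q-\sigma_0}\cE.$$
Sum over $\tau=2^j\beta^{1-\sigma_0}$, $j\ge0$. As $(1-\sigma_0)(q+\sigma_0)\le q-\eps$, the result is $O(\beta^{-q+\eps}\cE)$. We are left with
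$$X'=X\cap\{U\le\beta^{1-\sigma_0}\}.$$

\subsection{Types far from the Knapp example}
On $X$ we have $\sum_{\mu\text{ curved}}|H_{i,\mu}h|>\beta/2$ for $i=1,2$. Hence $X'$ is covered by the sets $X^1_\mu\cap X^2_{\mu'}$ with $\mu,\mu'$ curved, where
$$X^i_\mu=X'\cap\{|H_{i,\mu}h|\ge c_\eps\beta\mu_d^{-\eps}\}.$$
Define
$$\Delta(\mu)=K_*\max\{\beta K_d,(\beta K_d)^{-1}\},$$
so that $\beta/\Delta\le\rho\le\beta\Delta$. On $X'$ we have $W_\mu f\le\beta^{1-\sigma_0}\mu_d^\eps$. Thus \eqref{key} with $\sigma=\pm\delta$ gives
$$m(X^i_\mu)\lc(\mu_d/\beta)^{C\eps}\Delta(\mu)^{-\delta}\beta^{-q}\cE,$$
where $C$ depends only on $d$.

Let $\delta_1=\delta_1(d)\in(0,1)$ be a small number, to be fixed below. If $\Delta\ge\beta^{-\delta_1}$, then $\mu_d/\beta\le\Delta^d\beta^{-d-1}\le\Delta^{(2d+1)/\delta_1}$. For $\eps$ small in terms of $\delta\delta_1$ we get $m(X^i_\mu)\lc\mu_d^{-\eps}\beta^{-q+\eps}\cE$, and this may be summed over all such $\mu$.

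\subsection{The remaining types}
Put $\lambda=\beta^{-1-\delta_1}$. If $\Delta(\mu)<\beta^{-\delta_1}$, then by \eqref{muK}
$$\mu_j\le\lambda^j\quad(1\le j\le d),\qquad\rho\le\beta^{1-\delta_1}.$$
There are $O((\log\lambda)^{2d})$ pairs $\mu,\mu'$ of such types. By \eqref{spec} and \eqref{supp}, the functions $F_1=\psi H_{1,\mu}h$ and $F_2=\psi H_{2,\mu'}h$ satisfy the hypotheses of Lemma \ref{bilinear} with $w\approx\lambda^{d-1}$ and $R\approx\lambda^d$. Using Lemma \ref{elem}(ii) we find
$$\int|F_1F_2|\,dm\lc\lambda^{d-1/2}\beta^{2-2\delta_1}\lambda^{d\eps}\int_\cC(1+|\xi|)^{-\eps}|\widehat h|^2d\xi.$$
On $X^1_\mu\cap X^2_{\mu'}$ we have $\beta\lambda^{-d\eps}\lc|F_i|\lc\lambda^{D-1}\|f\|_1$, by Lemma \ref{elem}(i). Consequently
\begin{align*}
m(X^1_\mu\cap X^2_{\mu'})&\lc(\beta\lambda^{-d\eps})^{-2-\theta}\lambda^{\theta(D-1)}\lambda^{d-1/2}\beta^{2-2\delta_1}\lambda^{d\eps}\,\cE\\
&\le\beta^{-q+1/2-C(\delta_1+\eps)}\cE,
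\end{align*}
with $C$ depending only on $d$. Choose $\delta_1=1/(8C)$, and then $\eps\le\delta_1$ as small as required above. The sum over all pairs is $O(\beta^{-q+\eps}\cE)$, which completes the proof. \qed

\section{Proof of Proposition \ref{weighted}}\label{proofweighted}

We use the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}; see also \cite{GLYZ}. Let $k\ge2$, $2\le Q<\infty$ and $\eta>0$. Suppose that $F_1,\dots,F_N$ are functions on $\R^k$, and that $\widehat{F_i}$ is supported within $O(N^{-k})$ of the arc $\{(v,\dots,v^k):(i-1)/N\le v\le i/N\}$. Then
\begin{equation}\label{BDG}
\Big\|\sum_iF_i\Big\|_Q^Q\le C_\eta N^{\eta+(Q/2-k(k+1)/2)_+}\Big(\sum_i\|F_i\|_Q^2\Big)^{Q/2}.
\end{equation}
By Fubini's theorem and Minkowski's inequality, \eqref{BDG} also holds in $\R^{d+1}$ if the support condition is imposed on $k$ of the coordinates.

\subsection{Reductions}
Let $Q=2P-2$ and $H=H_{J_0}$. We shall often use
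\begin{equation}\label{moderate}
\omega(x+v)\lc(1+|v|)^{n_0}\omega(x),\qquad n_0=d(d+2).
\end{equation}
In particular $W_\mu f(z+v)\lc(1+\mu_d|v|)^{n_0}W_\mu f(z)$ on $\R^{d+1}$. The function $\psi Hh$ has Fourier support in a ball of radius $O(\mu_d)$. It follows that $|\psi Hh|^Q(W_\mu f)^{2-P}$ is dominated by its convolution with $\mu_d^{d+1}(1+\mu_d|z|)^{-d-2}$. So its integral against $m$ is $O(\mu_d)$ times its Lebesgue integral. As $\mu_d\le\prod_kK_k^k$, it suffices to prove
\begin{equation}\label{leb}
\int_{\R^{d+1}}\frac{|\psi Hh|^Q}{(W_\mu f)^{P-2}}\,dz\lc\mu_d^\eps\prod_{k=1}^dK_k^{-\min\{P,\,1+k(k+1)/2\}}\int_{\Xi_\mu}|\widehat h|^2.
\end{equation}

Let $N$ be a large integer depending on $d$, $P$ and $\eps$. A smooth partition of unity in $y/\mu$ splits $a$ into $O_N(1)$ symbols of type $\mu$. We may therefore assume that there are constants $\bar y_j$ with
\begin{equation}\label{frozen}
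|y_j/\mu_j-\bar y_j|\le N^{-d}\quad\text{on }{\rm supp}\,a,\qquad1\le j\le d.
\end{equation}
For $N$-adic intervals $J\subset[0,1]$ define
$$F_J=\psi H_{J\cap J_0}h,\qquad w_J=W_{N^{-d}\mu,J}f,\qquad\cD(J)=\int_{\R^{d+1}}|F_J|^Qw_J^{2-P}dz.$$
Both $F_J$ and $w_J$ are additive in $J$, and $w_J$ is comparable to $W_{\mu,J}f$ with constants depending on $N$. So we have to bound $\cD([0,1])$.

Let $J$ have length $r=N^{-i}$, and let $J'$ run over its $N$ children. We always have
\begin{equation}\label{trivial}
\cD(J)\le N^Q\sum_{J'}\cD(J').
\end{equation}
Call $r$ \emph{regular of order $k$}, where $k\ge2$, if $[N^{-2d}r,N^{2d}r]\subset[\rho_{k-1},\rho_k]$.

\begin{lemma}\label{step}
If $r$ is regular of order $k$ then, with $C$ independent of $N$,
$$\cD(J)\le CN^{\eps/2+(P-1-k(k+1)/2)_+}\sum_{J'}\cD(J').$$
\end{lemma}

We first show how this implies \eqref{leb}. Choose $N$ with $C\le N^{\eps/2}$, and subdivide until the length lies in $[\rho_1,N\rho_1)$. There are at most $\log_NK_k$ regular steps of order $k$, and $O(d^2)$ other steps, for which we use \eqref{trivial}. Hence
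$$\cD([0,1])\lc\prod_{k\ge2}K_k^{\eps+(P-1-k(k+1)/2)_+}\sum_J\cD(J),$$
where the sum is over the final intervals. For these \eqref{dom} gives $|F_J|\lc w_J\lc\rho_1$. By Lemma \ref{elem}(ii),
$$\sum_J\cD(J)\lc\sum_J\|F_J\|_P^P\lc\rho_1^{P-2}\sum_J\|F_J\|_2^2\lc\rho_1^{P-2}\rho^2\int_{\Xi_\mu}|\widehat h|^2.$$
Since $\rho_1^{P-2}\rho^2=K_1^{-2}\prod_{k\ge2}K_k^{-P}$ and $\prod_kK_k\le L(1)\le2\mu_d$, we obtain \eqref{leb}.

\subsection{Proof of Lemma \ref{step}}
In this proof no implicit constant depends on $N$. Let $s_0$ be the left endpoint of $J$, and introduce the frequency coordinates
$$T\zeta=\big(r^j\Phi_\zeta^{(j)}(s_0)/L(r)\big)_{j=0}^d.$$
For $s=s_0+rv\in\overline J$, Taylor's formula reads
\begin{equation}\label{taylor}
r^j\Phi_\zeta^{(j)}(s_0)=\sum_{i=j}^d\frac{(-v)^{i-j}}{(i-j)!}\,r^i\Phi_\zeta^{(i)}(s)+O(r^{d+1}|\xi|).
\end{equation}

{\it The Fourier supports.} Put $\mu_0=1$. Regularity gives $L(r)=\mu_kr^k$ and
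$$\mu_ir^i\le N^{-2d}L(r)\quad(0\le i\le d,\ i\ne k),\qquad\mu_dr^{d+1}\le N^{-2d}L(r).$$
In particular $\mu_k\ge8\mu_{k-1}$, so that $|\bar y_k|\approx1$ by \eqref{supp} (unless $a=0$). Let $\zeta\in{\rm supp}\,\widehat{F_{J'}}$, and take $s=s_0+rv\in\overline{J'}$ as in \eqref{spec}. Then \eqref{frozen} and \eqref{taylor} show that
$$(T\zeta)_j=\bar y_k\frac{(-v)^{k-j}}{(k-j)!}+O(N^{-d}),\qquad0\le j<k.$$
After reordering and a bounded dilation of these $k$ coordinates, this is the support condition for \eqref{BDG}.

\medskip

{\it The weights.} Let $s\in J$ and $z=(x,t)$. The $j$th component of $\mu\,G_s^{-1}(x+t\gamma(s))$ equals $\inn{\zeta^j}z$, where $\zeta^j$ is determined by $\Phi^{(j)}_{\zeta^j}(s)=\mu_j$ and $\Phi^{(i)}_{\zeta^j}(s)=0$ for $0\le i\le d$, $i\ne j$. Since $\mu_jr^j\le L(r)$, formula \eqref{taylor} gives $|T\zeta^j|\lc1$.

Now pass to the spatial variable $z'$ defined by $z=T^tz'$, which is dual to $T\zeta$; the Jacobian is the same on both sides of the asserted inequality. By \eqref{moderate},
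\begin{equation}\label{wconst}
w_{J'}(z'+v')\lc(1+N^{-d}|v'|)^{n_0}w_{J'}(z'),
\end{equation}
and the same holds for $w_J$.

\medskip

{\it Local decoupling.} Tile the $z'$-space by cubes $B$ of side $N^d$, with centers $z_B$. Let $\eta_B$ be translates of an adapted Schwartz function, with $|\eta_B|\ge1$ on $B$ and Fourier support in the ball of radius $N^{-d}$. The functions $\eta_BF_{J'}$ still satisfy the support condition. Put $p_{J'}=\|\eta_BF_{J'}\|_Q$. Since $Q/2=P-1$, \eqref{BDG} yields
$$\int_B|F_J|^Q\lc N^{\eps/2+(P-1-k(k+1)/2)_+}\Big(\sum_{J'}p_{J'}^2\Big)^{Q/2}.$$
By H\"older's inequality and $\sum_{J'}w_{J'}=w_J$,
$$\Big(\sum_{J'}p_{J'}^2\Big)^{Q/2}\le w_J(z_B)^{P-2}\sum_{J'}p_{J'}^Q\,w_{J'}(z_B)^{2-P}.$$
Divide by $w_J(z_B)^{P-2}$, and use \eqref{wconst} to move the weights inside the integrals. The result is
\begin{multline*}
\int_B|F_J|^Qw_J^{2-P}\lc N^{\eps/2+(P-1-k(k+1)/2)_+}\\
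\times\sum_{J'}\int|\eta_B|^Q\big(1+N^{-d}|z'-z_B|\big)^{n_0P}|F_{J'}|^Qw_{J'}^{2-P}dz'.
\end{multline*}
Summation over $B$ proves the lemma, and with it the proposition. \qed

\section{Appendix: Curves of finite type}\label{app}

Because Theorem \ref{main} holds in every dimension $d\geq3$, it also applies to degenerate curves.

\begin{theorem}
Let $d\ge3$, and let $\gamma:[0,1]\to\R^n$ be a smooth curve such that $\gamma'(s),\dots,\gamma^{(d)}(s)$ span $\R^n$ for every $s$. Then $M:L^{d,1}(\R^n)\to L^{d,\infty}(\R^n)$ and $M_\loc:L^{d,1}(\R^n)\to L^d(\R^n)$ are bounded. If $\gamma(s_0)$ is not in the span of $\gamma'(s_0),\dots,\gamma^{(d-1)}(s_0)$ for some $s_0$, then none of the Lorentz exponents can be improved.
\end{theorem}

\begin{proof}
Near any parameter value we can append $d-n$ polynomial coordinates to $\gamma$ so as to obtain a nondegenerate curve $\Gamma$ in $\R^d$. By compactness it is enough to treat one such arc. Let $E\subset\R^n$ and $E'=E\times[-R,R]^{d-n}$. If $t\le t_0$ and $|x'|_\infty\le R-Ct_0$, then the average of $1_{E'}$ along $(x,x')+t\Gamma$ equals the average of $1_E$ along $x+t\gamma$. Apply Theorem \ref{main} to $1_{E'}$, divide the $d$th powers of the norms by $R^{d-n}$, and let first $R$ and then $t_0$ tend to infinity. This proves both bounds for characteristic functions, and hence on $L^{d,1}$.

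Under the last hypothesis the vector $e$ of \S\ref{lower} exists, and the examples based on \eqref{knapp} apply without change.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDH} D. Beltran, J. Duncan and J. Hickman, \emph{Off-diagonal estimates for the helical maximal function}, arXiv:2305.17133.

\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sharp $L^p$ bounds for the helical maximal function}, arXiv:2102.08272.

\bibitem{BS} J. Bennett and A. Seeger, \emph{The Fourier extension operator on large spheres and related oscillatory integrals}, arXiv:math/0608129.

\bibitem{Bo1} J. Bourgain, \emph{Estimations de certaines fonctions maximales}, C. R. Acad. Sci. Paris S\'er. I Math. 301 (1985), 499--502.

\bibitem{Bo2} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986), 69--85.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016), 633--682.

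\bibitem{CLPY} A. Carbery, Z. K. Li, Y. Pang and P.-L. Yung, \emph{A weighted formulation of refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve}, J. Geom. Anal. 36 (2026), Paper No. 48.

\bibitem{GGW} S. Gan, S. Guo and H. Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, Camb. J. Math. 12 (2024).

\bibitem{GMO} S. Gan, D. Maldague and C. Oh, \emph{Sharp local smoothing estimates for curve averages}, arXiv:2507.09696.

\bibitem{GOS} S. Gan, C. Oh and J. Shin, \emph{Sharp helical maximal estimates in all dimensions}, arXiv:2610.37250.

\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. 143 (2021), 1983--1998.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

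\bibitem{KLO1} H. Ko, S. Lee and S. Oh, \emph{Maximal estimates for averages over space curves}, Invent. Math. 228 (2022), 991--1035.

\bibitem{KLO2} H. Ko, S. Lee and S. Oh, \emph{Sharp smoothing properties of averages over curves}, Forum Math. Pi 11 (2023), e4.

\bibitem{L} S. Lee, \emph{Endpoint estimates for the circular maximal function}, Proc. Amer. Math. Soc. 131 (2003), 1433--1442.

\bibitem{OW} C. Oh and J. Woo, \emph{Improved $L^p$ bounds for the helical maximal function in dimensions $n\ge5$}, arXiv:2609.17466.

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007), 61--103.

\bibitem{Sc} W. Schlag, \emph{A generalization of Bourgain's circular maximal theorem}, J. Amer. Math. Soc. 10 (1997), 103--122.

\bibitem{STW} A. Seeger, T. Tao and J. Wright, \emph{Endpoint mapping properties of spherical maximal operators}, J. Inst. Math. Jussieu 2 (2003), 109--144.

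\end{thebibliography}

\end{document}
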